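\documentclass[11pt,leqno]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Subsection}[1]{\subsection{ #1} ${}^{}$}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\D{{\mathbb D}}
\def\Sph{{\mathbb S}}
\def\CC{\mathcal {C}}
\def\CD{\mathcal {D}}
\def\CE{\mathcal {E}}
\def\CH{\mathcal {H}}
\def\CL{\mathcal {L}}
\def\CM{\mathcal {M}}
\def\CO{\mathcal {O}}
\def\CS{\mathcal {S}}
\def\CW{\mathcal {W}}
\def\re{\mathop{\rm Re}\nolimits}
\def\im{\mathop{\rm Im}\nolimits}

\numberwithin{equation}{section}

\title[Blow-up at the De~Sitter--Kerr Cauchy horizon]{Blow-up of the local energy at the Cauchy horizon of all subextremal De~Sitter--Kerr black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

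\begin{document}

\begin{abstract}
We study linear waves with smooth initial data inside a rotating De Sitter--Kerr black hole. For all subextremal parameters, a generic solution of the wave or Klein--Gordon equation has infinite local energy at the Cauchy horizon, and a generic solution of the linearized Einstein equations is not $H^{1}$ there in any gauge. This is the linear form of Christodoulou's strong cosmic censorship conjecture for these space-times. The singularity is carried by the resonances of the co-rotating photon orbit.
\end{abstract}

\maketitle

\section{Introduction}

Rotating and charged black holes contain a Cauchy horizon, beyond which the initial data no longer determine the space-time. The strong cosmic censorship conjecture, in the form given by Christodoulou \cite{Ch09}, predicts that a generic perturbation cannot be continued through this horizon with square integrable Christoffel symbols. Its linear form asks whether generic waves fail to be in $H^{1}_{\rm loc}$ there. Without cosmological constant this instability is well understood. We refer to Luk--Oh \cite{LuOh17} for the Reissner--Nordstr\"om metric, and to Luk--Sbierski \cite{LuSb16}, Dafermos--Shlapentokh-Rothman \cite{DaSh17} and Sbierski \cite{Sb23} for the Kerr metric.

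With a positive cosmological constant, the question becomes one about resonances. Waves decay exponentially outside the black hole, at a rate $\gamma$ given by the distance from the non-zero resonances to the real axis. This decay competes with the blue-shift at the Cauchy horizon, whose rate is the surface gravity $\kappa_{-}$. For charged spherical and for slowly rotating black holes, Hintz and Vasy \cite{HiVa17} proved that waves with smooth data have regularity $H^{1/2 + \gamma / \kappa_{-} - 0}$ at the Cauchy horizon. Since $\kappa_{-}$ vanishes at extremality, censorship was expected to fail for rapidly rotating De Sitter--Kerr black holes (see Chambers--Moss \cite{ChMo94} and the conjecture of Dafermos \cite{Da14}). For nearly extremal charges, numerical computations do indicate a failure \cite{CCDHJ18, DaDiSo24, Sa26}; see also Hintz \cite{Hi25}. Dafermos and Shlapentokh-Rothman \cite{DaSh18} obtained blow-up for all subextremal parameters, but for rough initial data.

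The work closest to this paper is that of Dias, Eperon, Reall and Santos \cite{DERS18}. They predicted that, contrary to the earlier expectation, censorship holds for smooth perturbations of every subextremal De Sitter--Kerr black hole, because of the modes located at the co-rotating equatorial photon orbit. The idea of using these modes is theirs. Their argument rests on geometric optics and numerical computations, and three points are missing for a proof. First, the resonances must be constructed; the description of S\'a Barreto--Zworski \cite{SaZw97} and Dyatlov \cite{Dy12} covers only zero or slow rotation. Second, their width must be shown to be less than $\kappa_{-} /2$ for all parameters. Third, the resonant states must really be singular at the Cauchy horizon. This last point is not automatic. For the BTZ black hole the singular part of the least damped modes vanishes, and censorship fails for this reason \cite{DiReSa19}. We prove the three points here. To our knowledge, blow-up for smooth data was not known for any rapidly rotating De Sitter--Kerr black hole.

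As in the work of Bony and H\"afner \cite{BoHa08} on the De Sitter--Schwarzschild metric, one fixes the angular momentum, takes its inverse as a semi-classical parameter, studies the radial equation on a complex deformation of the Regge--Wheeler line, and reads the behavior of the waves from the position of the resonances. In \cite{BoHa08} the zone of the photon sphere limits the decay of the local energy. Here the same zone produces the blow-up. To see this, we continue the radial solution along a closed contour around the three horizons.

Let $M , \Lambda > 0$ and $a \neq 0$. We may assume $a > 0$. We put $\alpha = \Lambda a^{2} /3$, $\Xi = 1 + \alpha$ and
\begin{equation*}
\Delta (r) = (r^{2} + a^{2}) \Big( 1 - \frac{\Lambda}{3} r^{2} \Big) - 2 M r , \qquad D (x) = (1 - x^{2}) (1 + \alpha x^{2}) , \qquad \rho^{2} = r^{2} + a^{2} x^{2} ,
\end{equation*}
where $x \in [-1,1]$ is the cosine of the polar angle on $\Sph^{2}$. Our only assumption is that the black hole is subextremal: $\Delta$ has four simple roots
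\begin{equation*}
r_{n} < 0 < r_{-} < r_{+} < r_{c} .
\end{equation*}
The last three are the radii of the Cauchy, event and cosmological horizons. The metric $g$ is given by
\begin{gather}
\rho^{2} g^{-1} = \Delta \partial_{r}^{2} + D \partial_{x}^{2} - \Delta^{-1} X^{2} + D^{-1} Z^{2} , \label{a1} \\
X = \Xi \big( (r^{2} + a^{2}) \partial_{t} + a \partial_{\varphi} \big) , \qquad Z = \Xi \big( a (1 - x^{2}) \partial_{t} + \partial_{\varphi} \big) , \nonumber
\end{gather}
and the surface gravity of the Cauchy horizon is
\begin{equation*}
\kappa_{-} = \frac{- \Delta ' (r_{-})}{2 \Xi (r_{-}^{2} + a^{2})} > 0 .
\end{equation*}

Let $r_{*}$ and $r_{\sharp}$ be primitives of $\Xi (r^{2} + a^{2}) / \Delta$ and $\Xi a / \Delta$ between the roots of $\Delta$. The ingoing and outgoing coordinates are
\begin{equation*}
(v , \varphi_{+}) = (t + r_{*} , \varphi + r_{\sharp}) , \qquad (w , \varphi_{-}) = (t - r_{*} , \varphi - r_{\sharp}) .
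\end{equation*}
In both systems $g$ is analytic across the horizons. The space-time $\CM$ is the union of the ingoing chart $\R_{v} \times ] r_{-} , r_{c} [ \times \Sph^{2}$ and of the outgoing chart $\R_{w} \times ] r_{+} , + \infty [ \times \Sph^{2}$, glued over $r_{+} < r < r_{c}$. Inside the black hole, $r$ decreases towards the future. Using the outgoing coordinates in this region, we attach to $\CM$ the Cauchy horizon
\begin{equation*}
\CC = \R_{w} \times \{ r_{-} \} \times \Sph^{2} ,
\end{equation*}
on which $v = + \infty$. A half-ball is the intersection $U$ of $\{ r > r_{-} \}$ with a small coordinate ball centered on $\CC$, and $H^{\sigma} (U)$ is the space of restrictions to $U$ of elements of $H^{\sigma} ( \R^{4} )$. A function or a tensor is $H^{\sigma}$ near $p \in \CC$ if it belongs to $H^{\sigma} (U)$ for some half-ball centered at $p$.

We fix a smooth function $t_{*}$ on $\CM$ with spacelike level sets, which differs from $v$ and $w$ by functions of $r$ (see for example \cite{PeVa}). The data are given on
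\begin{equation*}
\Sigma = \{ t_{*} = 0 , \ r_{1} \leq r \leq r_{2} \} , \qquad r_{-} < r_{1} < r_{+} , \quad r_{2} > r_{c} .
\end{equation*}
Let $\CD$ be the interior of the future domain of dependence of $\Sigma$, and let $\CC_{\Sigma}$ be the set of centers of the half-balls contained in $\CD$. As recalled in Section \ref{s31}, $\CC_{\Sigma}$ contains all the points of $\CC$ with $w$ large enough.

We consider two equations. The first one is
\begin{equation} \label{a2}
( \Box_{g} - \mu ) \psi = 0 , \qquad \mu \in \R ,
\end{equation}
with real Cauchy data in $\CE_{0} = C^{\infty} ( \Sigma )^{2}$. The second one is the linearization of ${\rm Ric} (g) = \Lambda g$ at the metric \eqref{a1}. Its data form the space $\CE_{2}$ of smooth real solutions of the linearized constraints on $\Sigma$. They determine a solution $h$ in $\CD$ up to a gauge term $\CL_{\xi} g$, and in harmonic gauge $h$ can be chosen to depend linearly and continuously on them (see \cite{FeHu13}). Both $\CE_{0}$ and $\CE_{2}$ are Fr\'echet spaces. We call a subset of such a space {\it negligible} if it is contained in a countable union of linear subspaces, each of which is meager and of infinite codimension.

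The size of the singularity is governed by the following quantity.

\begin{proposition}\sl \label{p1}
The function $r^{2} / ( a + \sqrt{\Delta (r)} )$ reaches its minimum $\delta$ over $[ r_{+} , r_{c} ]$ at a unique point $r_{0}$, and $r_{+} < r_{0} < r_{c}$. Let
\begin{equation} \label{a3}
b = a + \delta , \qquad c = 1 + \frac{\Lambda \delta^{2}}{3} , \qquad \nu = \frac{\sqrt{3 c \Delta (r_{0})}}{\Xi \, r_{0} \, b} .
\end{equation}
Then
\begin{equation} \label{a4}
\beta : = \frac{\nu}{2 \kappa_{-}} < \frac{1}{2} .
\end{equation}
\end{proposition}

Geometrically, $r_{0}$ is the radius of the co-rotating equatorial photon orbit, $1/b$ is its angular velocity and $\nu$ is its Lyapunov exponent. Inequality \eqref{a4} was observed numerically in \cite{DERS18}. It is proved in Section \ref{s21}. We can now state our main result.

\begin{theorem}\sl \label{mainth}
Consider any subextremal De Sitter--Kerr black hole with $a \neq 0$.

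$(i)$ Let $\mu \in \R$. For all data outside a negligible subset of $\CE_{0}$, the solution $\psi$ of \eqref{a2} has the following property: for every $p \in \CC_{\Sigma}$ and every $\sigma > \frac{1}{2} + \beta$, it is not $H^{\sigma}$ near $p$. In particular
\begin{equation} \label{a5}
\int_{U} \vert \partial \psi \vert^{2} = + \infty
\end{equation}
for every half-ball $U \subset \CD$, where $\partial \psi$ is the coordinate gradient.

$(ii)$ For all data outside a negligible subset of $\CE_{2}$, the solution $h$ of the linearized Einstein equations has the following property: for every $p \in \CC_{\Sigma}$, every $\sigma > \frac{1}{2} + \beta$ and every smooth vector field $\xi$ on $\CD$, the tensor $h + \CL_{\xi} g$ is not $H^{\sigma}$ near $p$. In particular, there is no gauge in which $h$ is $H^{1}$ near a point of $\CC_{\Sigma}$.
\end{theorem}

\begin{remark}\rm
a) By Baire's theorem the singular data are dense. They are also generic in the sense of codimension. Indeed, let $f_{1}$ lie outside the countably many subspaces. For any data $f$, the line $f + \R f_{1}$ meets each of them at most once, so $f + \varepsilon f_{1}$ is singular for all but countably many $\varepsilon$.

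b) The singular solutions which we construct are real analytic in $\CM$, and no condition is imposed on $\xi$ at the Cauchy horizon.

c) Theorem \ref{t2} below gives resonances whose imaginary parts tend to $- \nu /2$. Thus the spectral gap always satisfies $\gamma \leq \nu /2 < \kappa_{-} /2$. Other resonances may be closer to the real axis, and we do not claim that the exponent $\frac{1}{2} + \beta$ is optimal.

d) Resonance expansions are known in the whole subextremal range \cite{PeVa}, and so is mode stability for an interval of masses containing $0$ \cite{Hi26}. These results bound the solutions from above. We do not use them.
\end{remark}

\begin{remark}\rm
The theorem is linear, and we make no claim about the nonlinear Einstein equations. It does not extend to all charged black holes either: in the extremal limit of the De Sitter--Reissner--Nordstr\"om family, $\kappa_{-}$ tends to $0$ whereas the Lyapunov exponent does not, so \eqref{a4} is false.
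\end{remark}

The proof reduces to the study of two ordinary differential equations, which is carried out in Section \ref{s2}. We return to the space-time in Section \ref{s3}.

\section{Resonances of the co-rotating photon orbit.} \label{s2}

Let $s \in \{ 0 , -2 \}$ and $\mu \in \R$. We look for modes of the form
\begin{equation} \label{b0}
\psi = e^{- i \lambda t + i m \varphi} \Delta^{- s/2} u (r) S (x) ,
\end{equation}
where $m$ is a large positive integer. We put
\begin{equation*}
K (r) = \Xi \big( \lambda (r^{2} + a^{2}) - a m \big) , \qquad H (x) = \Xi \big( a \lambda (1 - x^{2}) - m \big) , \qquad N = K - \frac{i s}{2} \Delta ' .
\end{equation*}
The separated equations are
\begin{gather}
- (D S')' + \Big( \frac{(H + s D' /2)^{2}}{D} - 2 s H' + \mu a^{2} x^{2} \Big) S = A S , \label{b1} \\
( \Delta u')' + \Big( \frac{N^{2}}{\Delta} + 2 i s K' - \mu r^{2} - A \Big) u = 0 , \label{b2}
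\end{gather}
with $A \in \C$. For $s = 0$, it follows from \eqref{a1} that \eqref{b0} then solves \eqref{a2}. For $s = -2$ and $\mu = \frac{2}{3} \Lambda (2 s^{2} + 1) = 6 \Lambda$, these are the separated Teukolsky equations \cite{ChMo94, SuTaUm98}, written for the radial unknown $u$ instead of $\Delta^{-s/2} u$ and with a shifted separation constant.

A solution of \eqref{b2} on $] r_{+} , r_{c} [$ will always be continued holomorphically to $\im r > 0$, and from there to the rest of the real axis. We say that a function {\it has the exponent} $e$ at a point $r_{j}$ if it is the product of $(r - r_{j})^{e}$ by a function holomorphic near $r_{j}$. The roots of $\Delta$ are regular singular points of \eqref{b2}, with indicial roots $\pm i n_{j}$, where
\begin{equation*}
n_{j} = \frac{N (r_{j})}{\Delta ' (r_{j})} = \frac{K (r_{j})}{\Delta ' (r_{j})} - \frac{i s}{2} , \qquad j \in \{ n , - , + , c \} .
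\end{equation*}
The indicial roots of \eqref{b1} at $x = \pm 1$ are $(m \pm s)/2$ and its opposite. Finally, we write
\begin{equation*}
\varpi = \Xi / b , \qquad P (r) = r^{2} - a \delta .
\end{equation*}

\begin{theorem}\sl \label{t2}
For all $m$ large enough, there exist $\lambda = \lambda_{m}$, $A = A_{m}$ and non-zero solutions $S$, $u$ of \eqref{b1}, \eqref{b2} with the following properties.

i) As $m \to + \infty$,
\begin{equation} \label{b3}
\lambda_{m} = \frac{m}{b} + (1 - i) \frac{\nu}{2} + o (1) , \qquad A_{m} = m^{2} \varpi^{2} \delta^{2} + \CO (m) .
\end{equation}

ii) The function $S$ has the exponent $(m \pm s)/2$ at $x = \pm 1$. The function $u$ has the exponent $- i n_{+}$ at $r_{+}$ and the exponent $i n_{c}$ at $r_{c}$.

iii) The function $u$ does not have the exponent $i n_{-}$ at $r_{-}$.
\end{theorem}

Part {\it ii)} says that \eqref{b0} is regular on the axis and across the event and cosmological horizons, so that $\lambda_{m}$ is a resonance. Part {\it iii)} says that the resonant state is singular on $\CC$.

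In the angular variable, the state lives at the bottom of a well located at the equator. In the radial variable, it lives at the top of a barrier located at $r_{0}$. A complex dilation turns the barrier into a well, and one lemma then covers both equations. This treatment of barrier tops goes back to Briet--Combes--Duclos \cite{BrCoDu87} and Sj\"ostrand \cite{Sj87}; for black holes, see \cite{SaZw97, BoHa08}.

Inside the black hole, the leading part of $K$ changes sign. For this reason the WKB approximation of $u$ on $] r_{-} , r_{+} [$ sees only the branch which is regular on $\CC$, and cannot give {\it iii)}. We use instead the monodromy of \eqref{b2} and the negative root $r_{n}$. Monodromy and the unphysical singular points have been used for other questions on black holes in \cite{MoNe03, CLMR13, CaTe22}.

\Subsection{The photon orbit.} \label{s21}

We prove Proposition \ref{p1} and collect some identities. The function $\sqrt{\Delta}$ has infinite slope at $r_{+}$ and $r_{c}$, so the minimum $\delta$ is not reached at these points. Let $r_{0}$ be a point where it is reached. Then $P - \delta \sqrt{\Delta}$ is non-negative on $[ r_{+} , r_{c} ]$, positive at the end points and zero at $r_{0}$. Hence
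\begin{equation} \label{b4}
P > 0 \ \text{ on } [ r_{+} , r_{c} ] , \qquad \text{and} \qquad P = \delta \sqrt{\Delta} , \quad 2 \Delta P' = P \Delta ' \ \text{ at } r_{0} .
\end{equation}
The quartic $P^{2} - \delta^{2} \Delta$ has leading coefficient $c$, no cubic term, no constant term and a double root at $r_{0}$. Therefore
\begin{equation} \label{b5}
P^{2} - \delta^{2} \Delta = c \, r (r - r_{0})^{2} (r + 2 r_{0}) = c ( r^{4} - 3 r_{0}^{2} r^{2} + 2 r_{0}^{3} r ) .
\end{equation}
In particular $r_{0}$ is unique. The coefficients of $r^{2}$ give
\begin{equation} \label{b6}
3 c r_{0}^{2} = 2 a \delta + (1 - \alpha ) \delta^{2} ,
\end{equation}
and it follows that
\begin{equation} \label{b7}
( \delta + a x^{2} )^{2} - \delta^{2} D (x) = c x^{2} ( 3 r_{0}^{2} + a^{2} x^{2} ) .
\end{equation}
At $r = r_{+}$ the left hand side of \eqref{b5} lies in $] 0 , r_{+}^{4} [$. Since $c \geq 1$, we get
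\begin{equation} \label{b8}
r_{+} > 2 r_{0} /3 .
\end{equation}

It remains to show that $\nu < \kappa_{-}$. We choose the unit of length so that $r_{0} = 1$. By \eqref{b4} we have $a \delta < 1$. Then \eqref{b6} gives $3 < 2 + \delta^{2}$, so $\delta > 1$. Using \eqref{b6} once more, we obtain
\begin{equation} \label{b9}
a < 1 , \qquad \sqrt{3 c} < b .
\end{equation}
For $0 \leq r \leq 1$, let
\begin{equation*}
q (r) = \sqrt{r (r+2)} , \qquad W (r) = \sqrt{c} \, (1 - r) q (r) , \qquad f (r) = r^{2} + W (r) .
\end{equation*}
Then \eqref{b5} reads $\delta^{2} \Delta = (f - a \delta ) (P - W)$. Since $f (0) = 0 < a \delta < f (r_{+})$, the function $f - a \delta$ vanishes somewhere in $] 0 , r_{+} [$. This point is a root of $\Delta$, so it is $r_{-}$. Thus
\begin{equation} \label{b10}
f (r_{-}) = a \delta , \qquad P (r_{-}) = - W (r_{-}) < 0 , \qquad \delta^{2} \Delta ' (r_{-}) = - 2 W (r_{-}) f' (r_{-}) .
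\end{equation}
We have $q' = (r+1)/q > 1$ and $q'' = - q^{-3} < 0$, so that
\begin{equation*}
f'' = 2 + \sqrt{c} \, \big( (1 - r) q'' - 2 q' \big) < 0 .
\end{equation*}
By strict concavity, $(1 - r_{-}) f' (r_{-}) > f (1) - f (r_{-}) = 1 - a \delta$. Let $G = q (r_{-}) / \sqrt{3}$. From \eqref{b10}, \eqref{a3} and \eqref{b4},
\begin{equation*}
\Xi \kappa_{-} = \frac{W (r_{-}) f' (r_{-})}{\delta^{2} (r_{-}^{2} + a^{2})} > \frac{\sqrt{3 c} \, G (1 - a \delta )}{\delta^{2} (r_{-}^{2} + a^{2})} , \qquad \Xi \nu = \frac{\sqrt{3 c} \, (1 - a \delta )}{\delta b} .
\end{equation*}
It is therefore enough to check that $\delta (r_{-}^{2} + a^{2}) \leq b G$. Note that $r_{-} \leq G$ because $r_{-} \leq 1$. Using $a \delta = f (r_{-})$ and then \eqref{b9}, we find
\begin{equation*}
\delta (r_{-}^{2} + a^{2}) = b r_{-}^{2} + a \sqrt{3 c} \, G (1 - r_{-}) \leq b r_{-} G + b G (1 - r_{-}) = b G .
\end{equation*}
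Proposition \ref{p1} is proved. We now return to an arbitrary unit of length.

\Subsection{Approximation by a complex harmonic oscillator.}

Let $\D = \{ z \in \C ; \ \vert z \vert < \nu \}$. We consider operators
\begin{equation*}
T_{m} (z) = - \partial_{Y} p_{m} (Y) \partial_{Y} + V_{m} (Y , z) , \qquad z \in \D ,
\end{equation*}
on open intervals $I_{m}$ which increase to $\R$. The coefficients are smooth in $Y$, $p_{m}$ is positive, and $z \mapsto V_{m} ( \cdot , z) - V_{m} ( \cdot , 0)$ is holomorphic with values in $L^{\infty} (I_{m})$. The following form of the harmonic approximation is sufficient for us.

\begin{lemma}\sl \label{l1}
Assume that $p_{m} \to 1$ and $V_{m} (Y , z) \to \omega^{2} Y^{2} + e (z)$, locally uniformly in $Y$ and uniformly in $z$, where $\re \omega > 0$ and $e$ is affine. Assume also that
\begin{equation} \label{b11}
\re ( e^{i \phi} V_{m} ) + C \geq C^{-1} \big( \vert V_{m} \vert + \min ( Y^{2} , m ) \big) ,
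\end{equation}
for some constants $C > 0$ and $\phi \in ] - \pi /2 , \pi /2 [$. Then, for $m$ large, there is a holomorphic function $E_{m}$ on $\D$ such that $T_{m} (z) u = E_{m} (z) u$ has a non-zero solution in $L^{2} (I_{m})$, and $E_{m} (z) \to \omega + e (z)$ uniformly on $\D$.
\end{lemma}

\begin{proof}
By \eqref{b11}, $e^{i \phi} T_{m} (z)$ is sectorial on $C_{0}^{\infty} (I_{m})$. We take its Friedrichs extension (see \cite[Chapter VI]{Ka76}). We do the same for $T (z) = - \partial_{Y}^{2} + \omega^{2} Y^{2} + e (z)$, whose potential satisfies the limit of \eqref{b11}. The form domain of $T (z)$ is $\{ u \in H^{1} ( \R ) ; \ Y u \in L^{2} \}$, so its resolvent is compact. The point $\zeta = - (C+1) e^{- i \phi}$ is in the resolvent set of all these operators. Let $R_{m} (z)$ and $R (z)$ be their resolvents at $\zeta$, seen as operators on $L^{2} ( \R )$ by restriction and extension by zero. They are holomorphic in $z$.

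Suppose that $f_{m} \rightharpoonup f$ weakly in $L^{2}$ and that $z_{m} \to z \in \overline{\D}$. By \eqref{b11}, $u_{m} = R_{m} (z_{m}) f_{m}$ satisfies
\begin{equation*}
\int p_{m} \vert u_{m}' \vert^{2} + \big( 1 + \min ( Y^{2} , m ) \big) \vert u_{m} \vert^{2} \, d Y \lesssim 1 .
\end{equation*}
Thus $(u_{m})$ is relatively compact in $L^{2} ( \R )$. Any limit point $u$ is in the form domain of $T (z)$ and solves $(T (z) - \zeta ) u = f$ in the sense of distributions. Hence $u_{m} \to R (z) f$ in norm. The same argument applies along subsequences, and $R (z_{m}) f_{m} \to R (z) f$ by compactness. Arguing by contradiction, we conclude that
\begin{equation*}
\sup_{z \in \D} \Vert R_{m} (z) - R (z) \Vert \longrightarrow 0 .
\end{equation*}

The kernel of $T (z) - \omega - e (z)$ is spanned by $u_{0} = e^{- \omega Y^{2} /2}$. Every $f$ in the range of this operator satisfies $\int f u_{0} = 0$, whereas $\int u_{0}^{2} \neq 0$. So $( \omega + e (z) - \zeta )^{-1}$ is an algebraically simple eigenvalue of $R (z)$, isolated uniformly for $z \in \overline{\D}$. For $m$ large, the Riesz projector of $R_{m} (z)$ on a small circle around this point has rank one. The corresponding eigenvalue is holomorphic in $z$ and converges uniformly. We write it as $( E_{m} (z) - \zeta )^{-1}$.
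\end{proof}

\Subsection{The angular equation.}

From now on $\lambda = m / b + z$ with $z \in \D$. Then
\begin{equation} \label{b12}
H = - m \varpi ( \delta + a x^{2} ) + \Xi a z (1 - x^{2}) , \qquad K = m \varpi P + \Xi z (r^{2} + a^{2}) .
\end{equation}
We put $Y = \sqrt{m} \, x$ and $A = m^{2} \varpi^{2} \delta^{2} + m E$. After division by $m$, equation \eqref{b1} becomes $T_{m} (z) S = E S$ on $I_{m} = ] - \sqrt{m} , \sqrt{m} [$. Here $p_{m} = D (x)$ and, by \eqref{b7},
\begin{align*}
V_{m} = {} & \frac{m \varpi^{2} c x^{2} (3 r_{0}^{2} + a^{2} x^{2})}{D} - \frac{s \varpi ( \delta + a x^{2} ) D'}{D} + \frac{s^{2} D'^{2}}{4 m D} \\
& - \frac{2 \varpi \Xi a z ( \delta + a x^{2} )}{1 + \alpha x^{2}} + 4 s \varpi a x + \CO (m^{-1}) ,
\end{align*}
uniformly for $\vert x \vert < 1$. The second line is bounded and holomorphic in $z$. The first line is real and independent of $z$. Its first term is larger than $Y^{2} / C$ and its third term is non-negative. Its second term is $\CO ( \vert x \vert / D )$, so it is at most half the first one when $\vert x \vert \geq C / m$, and it is bounded otherwise. Thus \eqref{b11} holds with $\phi = 0$. Moreover
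\begin{equation*}
V_{m} \longrightarrow \omega_{0}^{2} Y^{2} - 2 \varpi \Xi a \delta z , \qquad \omega_{0} = \varpi r_{0} \sqrt{3 c} .
\end{equation*}
By Lemma \ref{l1}, equation \eqref{b1} has a non-zero solution $S \in L^{2} ( ] -1 , 1 [ )$ for
\begin{equation} \label{b13}
A = m^{2} \varpi^{2} \delta^{2} + m E_{m} (z) , \qquad E_{m} (z) = \omega_{0} - 2 \varpi \Xi a \delta z + o (1) ,
\end{equation}
with $E_{m}$ holomorphic on $\D$. Since $m$ is large, the only solutions which are square integrable near $x = \pm 1$ are those with the exponent $(m \pm s)/2$.

\Subsection{The radial equation outside the black hole.}

We insert \eqref{b13} in \eqref{b2} and use the coordinate $y = \int_{r_{0}}^{r} \Delta^{-1} d r$, which maps $] r_{+} , r_{c} [$ onto $\R$. By \eqref{b5} and \eqref{b12}, the equation becomes
\begin{equation} \label{b14}
\partial_{y}^{2} u + ( m^{2} k^{2} + m Q_{m} ) u = 0 , \qquad k = \varpi (r - r_{0}) \sqrt{c \, r (r + 2 r_{0})} ,
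\end{equation}
where
\begin{equation*}
Q_{m} = 2 \varpi \Xi z (r^{2} + a^{2}) P + i s \varpi ( 2 \Delta P' - P \Delta ' ) - \Delta E_{m} (z) + \CO (m^{-1}) .
\end{equation*}
This is a polynomial in $r$ of degree at most $6$, whose coefficients are holomorphic in $z$ and uniformly bounded. Let
\begin{equation*}
k_{1} = \partial_{y} k \vert_{y = 0} = \Delta (r_{0}) \omega_{0} > 0 .
\end{equation*}
At $r_{0}$, \eqref{b4} shows that the term containing $s$ vanishes and that $(r_{0}^{2} + a^{2}) P + a \delta \Delta = r_{0}^{2} b \sqrt{\Delta}$. Together with \eqref{b13} and \eqref{a3}, this gives
\begin{equation} \label{b15}
Q_{m} (r_{0}) \longrightarrow 2 \Xi^{2} r_{0}^{2} \sqrt{\Delta (r_{0})} \, z - k_{1} = k_{1} \Big( \frac{2 z}{\nu} - 1 \Big) .
\end{equation}

For $j \in \{ + , c \}$, the function $e^{\Delta ' (r_{j}) y}$ extends to a holomorphic coordinate near $r = r_{j}$, vanishing at $r_{j}$. Hence, for $\theta_{0} > 0$ small, $r$ and $k$ extend as bounded holomorphic functions of $y$ to
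\begin{equation*}
\CS = \{ \vert y \vert < \theta_{0} \} \cup \{ \vert \arg y \vert < \theta_{0} \} \cup \{ \vert \arg ( - y ) \vert < \theta_{0} \} ,
\end{equation*}
and converge exponentially at both ends. The limits of $k$ are not zero, and we may assume that $k$ vanishes only at $y = 0$. The function $L = y \partial_{y} k / k$ is then holomorphic. After decreasing $\theta_{0}$, both $L$ and $y \partial_{y} L$ are bounded in $\CS$. On the real axis, $\partial_{r} k$ has the sign of $2 r^{2} + 2 r_{0} r - r_{0}^{2}$, which is positive by \eqref{b8}. So $L \geq 0$ on $\R$, and for real $y \neq 0$,
\begin{equation} \label{b16}
\arg \frac{k (e^{i \theta} y)}{k (y)} = \int_{0}^{\theta} \re L ( e^{i \theta '} y ) \, d \theta ' = \theta L (y) + \CO ( \theta^{2} ) \in [ - \theta /2 , C \theta ] ,
\end{equation}
provided that $\theta > 0$ is small enough. We fix such a $\theta$.

On the line $y = e^{i \theta} Y / \sqrt{m}$, $Y \in \R$, equation \eqref{b14} reads $T_{m} (z) u = 0$ with
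\begin{equation*}
p_{m} = 1 , \qquad V_{m} = - e^{2 i \theta} ( m k^{2} + Q_{m} ) .
\end{equation*}
Let $\phi = ( \pi - \theta ) /2$. By \eqref{b16}, the argument of $e^{i \phi} e^{2 i \theta} k^{2}$ lies in $[ ( \pi + \theta ) /2 , \pi ]$. Since $Q_{m}$ is bounded and $m \vert k \vert^{2} \gtrsim \min ( Y^{2} , m )$, condition \eqref{b11} holds. By \eqref{b15},
\begin{equation*}
V_{m} \longrightarrow \omega^{2} Y^{2} - e^{2 i \theta} k_{1} \Big( \frac{2 z}{\nu} - 1 \Big) , \qquad \omega = - i e^{2 i \theta} k_{1} ,
\end{equation*}
and $\re \omega = k_{1} \sin 2 \theta > 0$. Lemma \ref{l1} provides an eigenvalue of $T_{m} (z)$ which is holomorphic in $z$ and converges uniformly to
\begin{equation*}
- e^{2 i \theta} k_{1} \Big( \frac{2 z}{\nu} - 1 + i \Big) .
\end{equation*}
By Rouch\'e's theorem, this eigenvalue vanishes at a point $z_{m} = (1 - i) \nu /2 + o (1)$ of $\D$. We take $\lambda_{m} = m / b + z_{m}$ and define $A_{m}$ by \eqref{b13}. This gives \eqref{b3}.

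For this value of $\lambda$, \eqref{b12} gives
\begin{equation} \label{b17}
n_{j} = m \eta_{j} + \CO (1) , \qquad \eta_{j} = \frac{\varpi P (r_{j})}{\Delta ' (r_{j})} .
\end{equation}
The roots of $\Delta$ have sum zero, so $\vert r_{n} \vert > r_{+}$ and $P (r_{n}) > 0$. By \eqref{b4} and \eqref{b10}, none of the real numbers $\eta_{j}$ vanishes. For $m$ large the difference $2 i n_{j}$ of the indicial roots is therefore not real, and \eqref{b2} has near each $r_{j}$ a basis of solutions
\begin{equation} \label{b18}
(r - r_{j})^{\pm i n_{j}} f_{j}^{\pm} (r) , \qquad f_{j}^{\pm} \text{ holomorphic} , \quad f_{j}^{\pm} (r_{j}) = 1 .
\end{equation}

The element $u \neq 0$ of the kernel of $T_{m} (z_{m})$ extends to a solution of \eqref{b14} in the simply connected set $\CS$. In particular it defines a solution of \eqref{b2} on $] r_{+} , r_{c} [$. At the two ends of $\CS$, the solutions \eqref{b18} behave like non-zero multiples of $e^{\pm i N (r_{j}) y}$, where $N (r_{j}) = m \varpi P (r_{j}) + \CO (1)$ and $P (r_{j}) > 0$. On $e^{i \theta} \R^{+}$, which corresponds to $r_{c}$, the one with the sign $+$ decays exponentially and the other one grows. On $e^{i \theta} \R^{-}$, which corresponds to $r_{+}$, the roles are exchanged. Since $u$ is square integrable on $e^{i \theta} \R$, it has the exponent $i n_{c}$ at $r_{c}$ and the exponent $- i n_{+}$ at $r_{+}$. Parts {\it i)} and {\it ii)} of Theorem \ref{t2} are proved.

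\Subsection{The radial equation inside the black hole.}

We prove part {\it iii)} by contradiction. Suppose that $u$ has the exponent $i n_{-}$ at $r_{-}$ for arbitrarily large values of $m$. In $\im r > 0$ we write
\begin{equation} \label{b19}
u (r) = (r - r_{-})^{i n_{-}} (r - r_{+})^{- i n_{+}} (r - r_{c})^{i n_{c}} \, \widetilde{u} (r) .
\end{equation}
The function $\widetilde{u}$ extends holomorphically across every point of $] r_{n} , + \infty [$. It solves a linear equation without singular point in $\im r < 0$, so it is holomorphic in $\C \setminus ] - \infty , r_{n} ]$.

For $\varepsilon > 0$ small, let $\Gamma$ be the positively oriented boundary of
\begin{equation*}
\{ r \in \C ; \ \vert r \vert < 1 / \varepsilon , \ \vert r - r_{n} \vert > \varepsilon \} \setminus ] - \infty , r_{n} ] .
\end{equation*}
It consists of a large circle, a small circle around $r_{n}$, and the two sides of the segment $[ - 1 / \varepsilon , r_{n} - \varepsilon ]$. It turns once around $r_{-}$, $r_{+}$ and $r_{c}$. By \eqref{b19}, continuation along $\Gamma$ multiplies $u$ by
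\begin{equation*}
\Theta = e^{2 \pi ( n_{+} - n_{-} - n_{c} )} .
\end{equation*}
The $\eta_{j}$ are the residues of $\varpi P / \Delta = \CO (r^{-2})$, so their sum is zero. Hence \eqref{b17} gives
\begin{equation} \label{b20}
\ln \vert \Theta \vert = 2 \pi m ( \eta_{n} + 2 \eta_{+} ) + \CO (1) .
\end{equation}
Both $P$ and $\Delta '$ are positive at $r_{n}$ and at $r_{+}$. Thus $\eta_{n} > 0$ and $\eta_{+} > 0$.

We now show that no solution can grow so fast along $\Gamma$. On $] - \infty , r_{n} ]$ we have $\Delta \leq 0$ and $P > 0$, so that
\begin{equation} \label{b21}
k^{2} = \varpi^{2} ( P^{2} - \delta^{2} \Delta ) > 0 \quad \text{on } ] - \infty , r_{n} ] .
\end{equation}
For $\varepsilon$ small, $\Gamma$ therefore avoids the zeros of $k^{2}$ as well as those of $\Delta$. We follow a continuous branch of $k$ along $\Gamma$, seen as a path, and put
\begin{equation*}
u_{\pm} = m^{-1} \Delta \partial_{r} u \pm i k u .
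\end{equation*}
Equation \eqref{b14}, with $\partial_{y} = \Delta \partial_{r}$, holds for complex $r$ and gives
\begin{equation*}
\partial_{r} u_{\pm} = \pm \frac{i m k}{\Delta} u_{\pm} + \CO_{\varepsilon} \big( \vert u_{+} \vert + \vert u_{-} \vert \big) \quad \text{on } \Gamma ,
\end{equation*}
uniformly in $m$. Moreover $\vert u_{+} \vert + \vert u_{-} \vert$ is uniformly equivalent to $\vert u \vert + m^{-1} \vert \partial_{r} u \vert$, which does not vanish. Gronwall's lemma yields
\begin{equation*}
\ln \vert \Theta \vert \leq m \int_{\Gamma} \Big\vert \im \Big( \frac{k \, d r}{\Delta} \Big) \Big\vert + \CO_{\varepsilon} (1) .
\end{equation*}
By \eqref{b21}, the two segments do not contribute to the integral. The large circle contributes $\CO ( \varepsilon )$ because $k / \Delta = \CO (r^{-2})$. On the small circle $r = r_{n} + \varepsilon e^{i \vartheta}$, we have $k \, d r / \Delta = ( \pm i \eta_{n} + \CO ( \varepsilon ) ) \, d \vartheta$. Therefore
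\begin{equation*}
\ln \vert \Theta \vert \leq m \big( 2 \pi \eta_{n} + \CO ( \varepsilon ) \big) + \CO_{\varepsilon} (1) .
\end{equation*}
Since $\eta_{+} > 0$, this contradicts \eqref{b20} if we first fix $\varepsilon$ small and then take $m$ large. The proof of Theorem \ref{t2} is complete.

\section{Proof of the main theorem} \label{s3}

\Subsection{The resonant states near the Cauchy horizon.} \label{s31}

Let us first recall why $\CC_{\Sigma}$ contains the points of $\CC$ with $w$ large. In outgoing coordinates,
\begin{equation*}
\rho^{2} g^{-1} = \Delta \partial_{r}^{2} - 2 X \partial_{r} + D \partial_{x}^{2} + D^{-1} Z^{2} .
\end{equation*}
It follows that, for $r_{-} < r < r_{+}$, the forms $d r$ and $d ( w + \Xi r )$ are timelike and have a negative scalar product. So $r$ and $w + \Xi r$ both increase along past directed causal curves in this region. A past inextendible causal curve which starts with $w$ large and $r < r_{1}$ thus reaches $r = r_{1}$ with $t_{*} > 0$. Afterwards it stays in $\{ r_{1} \leq r \leq r_{c} \}$ while $t_{*}$ decreases to $- \infty$, and it meets $\Sigma$.

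Let $\psi_{m}$ be the mode \eqref{b0} given by Theorem \ref{t2}, and let
\begin{equation*}
\Pi (r) = \prod_{j} (r - r_{j})^{i n_{j}} ,
\end{equation*}
defined from the upper half plane. We have $\Pi ' / \Pi = i N / \Delta$. So, between two roots of $\Delta$, $\Pi$ is a non-zero multiple of $\Delta^{s/2} e^{i ( \lambda r_{*} - m r_{\sharp} )}$. Therefore
\begin{align}
\Delta^{s} \psi_{m} & = C_{1} \, e^{- i \lambda v + i m \varphi_{+}} S (x) \, \Pi (r) u (r) , \label{c1} \\
\psi_{m} & = C_{2} \, e^{- i \lambda w + i m \varphi_{-}} S (x) \, \Pi (r)^{-1} u (r) , \label{c2}
\end{align}
with non-zero constants $C_{1}$, $C_{2}$. By Theorem \ref{t2} {\it ii)}, $\Pi u$ is analytic on $] r_{-} , r_{c} [$ and $\Pi^{-1} u$ is analytic on $] r_{+} , + \infty [$. We use \eqref{c1} and \eqref{c2} to extend the mode across the event horizon and the cosmological horizon respectively. By the same theorem, $e^{i (m \pm s) \varphi} S (x)$ is analytic on $\Sph^{2}$ near the pole $x = \pm 1$. In particular, for $s = 0$, $\psi_{m}$ is analytic on $\CM$, and it solves \eqref{a2} everywhere by analytic continuation.

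Changing coordinates inside the black hole, we see that \eqref{c2} also holds for $r_{-} < r < r_{+}$, with another non-zero constant. We decompose $u$ in the basis \eqref{b18} at $r_{-}$. By Theorem \ref{t2} {\it iii)}, the coefficient of the solution with the exponent $- i n_{-}$ is not zero. Hence
\begin{equation} \label{c3}
\psi_{m} = B_{m}^{0} + (r - r_{-})^{\tau_{m} - s} B_{m} , \qquad \tau_{m} = - \frac{2 i K (r_{-})}{\Delta ' (r_{-})} = \frac{i}{\kappa_{-}} \Big( \lambda_{m} - \frac{a m}{r_{-}^{2} + a^{2}} \Big) .
\end{equation}
Away from the axis, $B_{m}^{0}$ and $B_{m}$ are smooth up to $\CC$. The restriction of $B_{m}$ to $\CC$ is a non-zero multiple of $e^{- i \lambda w + i m \varphi_{-}} S (x)$, so it vanishes on no open subset of $\CC$. From \eqref{b3},
\begin{equation} \label{c4}
\re \tau_{m} = \beta + o (1) , \qquad \im \tau_{m} = \frac{m P (r_{-})}{\kappa_{-} b (r_{-}^{2} + a^{2})} + \beta + o (1) .
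\end{equation}
Since $P (r_{-}) \neq 0$, the numbers $\im \tau_{m}$ are non-zero and pairwise distinct for $m$ large.

The next lemma shows that such singularities cannot cancel each other. We write $\varrho = r - r_{-}$ and denote by $\chi \in \R^{3}$ the coordinates along $\CC$.

\begin{lemma}\sl \label{l2}
Let $U$ be a half-ball and $F = B_{0} + \sum_{j=1}^{J} \varrho^{e_{j}} B_{j}$, where $B_{j} \in C^{\infty} ( \overline{U} )$ and the numbers $\im e_{j}$ are non-zero and pairwise distinct. Assume that $B_{1}$ is not identically zero on $\{ \varrho = 0 \}$. If $F \in H^{\sigma} (U)$ for some $\sigma \in \R$, then $\sigma \leq \re e_{1} + \frac{1}{2}$.
\end{lemma}

\begin{proof}
We choose $\phi_{1} ( \chi )$ smooth and compactly supported in the open flat face of $U$, with $\int B_{1} (0 , \chi ) \phi_{1} ( \chi ) \, d \chi = 1$. Let $\ell_{0}$ be a large integer. The functions $\varrho^{\ell}$ and $\varrho^{e_{j} + \ell}$, for $0 \leq \ell \leq \ell_{0}$ and $1 \leq j \leq J$, are linearly independent on $] 1 , 2 [$. So there is $\phi_{0} \in C_{0}^{\infty} ( ] 1 , 2 [ )$ whose integral against $\varrho^{e_{1}}$ is $1$ and whose integral against all the others is $0$. For $\varepsilon$ small,
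\begin{equation*}
\Phi_{\varepsilon} = \varepsilon^{-1} \phi_{0} ( \varrho / \varepsilon ) \phi_{1} ( \chi )
\end{equation*}
is supported in $U$, and Taylor's formula in $\varrho$ gives
\begin{equation*}
\int F \Phi_{\varepsilon} = \varepsilon^{e_{1}} ( 1 + o (1) ) .
\end{equation*}
On the other hand $\Vert \Phi_{\varepsilon} \Vert_{H^{- \sigma} ( \R^{4} )} \lesssim \varepsilon^{\sigma - 1/2}$. For $\sigma \leq 0$ this follows by scaling. For $\sigma > 0$ the square of the norm is bounded by a multiple of
\begin{equation*}
\int_{\R} \vert \zeta \vert^{- 2 \sigma} \vert \widehat{\phi}_{0} ( \varepsilon \zeta ) \vert^{2} d \zeta = C \varepsilon^{2 \sigma - 1} ,
\end{equation*}
where $C$ is finite because $\widehat{\phi}_{0}$ vanishes to order $\ell_{0} + 1$ at $0$. Thus $\varepsilon^{\re e_{1}} \lesssim \varepsilon^{\sigma - 1/2}$ as $\varepsilon \to 0$, and the lemma follows.
\end{proof}

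\Subsection{Generic blow-up for the scalar equation.} \label{s32}

We prove part $(i)$ of Theorem \ref{mainth}, taking $s = 0$. We fix a countable family $\mathcal{U}$ of half-balls contained in $\CD$, with closures away from the axis, such that every neighborhood of a point of $\CC_{\Sigma}$ contains one of them. For $U \in \mathcal{U}$ and $\sigma > \frac{1}{2} + \beta$ rational, let
\begin{equation*}
\CE_{0} (U , \sigma ) = \{ f \in \CE_{0} ; \ \psi_{f} \in H^{\sigma} (U) \} ,
\end{equation*}
where $\psi_{f}$ is the solution with data $f$. If $\psi_{f}$ is $H^{\sigma '}$ near a point of $\CC_{\Sigma}$ for some $\sigma ' > \frac{1}{2} + \beta$, then $f$ belongs to one of these countably many linear subspaces.

By \eqref{c4}, there is $m_{0}$ such that $\re \tau_{m} + \frac{1}{2} < \sigma$ for all $m \geq m_{0}$. By \eqref{c3} and Lemma \ref{l2}, no non-trivial finite linear combination of the $\psi_{m}$, $m \geq m_{0}$, belongs to $H^{\sigma} (U)$. In $\CD$, $\psi_{m}$ is the solution generated by its own smooth data on $\Sigma$. These data are thus linearly independent modulo the complexification of $\CE_{0} (U , \sigma )$. So $\CE_{0} (U , \sigma )$ has infinite codimension, and in particular empty interior.

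The map $f \mapsto \psi_{f}$ is continuous from $\CE_{0}$ to $C^{\infty} (U)$, and the closed balls of $H^{\sigma} (U)$ are weakly compact. Hence the sets
\begin{equation*}
\{ f \in \CE_{0} ; \ \Vert \psi_{f} \Vert_{H^{\sigma} (U)} \leq j \} , \qquad j = 1 , 2 , \ldots ,
\end{equation*}
are closed. They have empty interior and their union is $\CE_{0} (U , \sigma )$, which is therefore meager.

Finally, Proposition \ref{p1} allows the value $\sigma = 1$. A function whose gradient is square integrable on a half-ball $U$ belongs to $H^{1} (U)$, so \eqref{a5} follows.

\Subsection{Generic blow-up for the linearized Einstein equations.}

We now take $s = -2$ and $\mu = 6 \Lambda$. The Teukolsky equation of Section \ref{s2} refers to the principal null tetrad $( l , n , {\bf e} , \overline{\bf e} )$ given by
\begin{equation*}
l = \frac{X}{\Delta} + \partial_{r} , \qquad n = \frac{X - \Delta \partial_{r}}{2 \rho^{2}} , \qquad {\bf e} = \frac{i Z - D \partial_{x}}{\sqrt{2 D} \, (r + i a x)} .
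\end{equation*}
If this tetrad is replaced by $( f l , f^{-1} n , e^{i \vartheta} {\bf e} , e^{- i \vartheta} \overline{\bf e} )$, with real functions $f \neq 0$ and $\vartheta$, a field $\psi$ of spin $-2$ is replaced by $f^{-2} e^{- 2 i \vartheta} \psi$. We use the classical construction of metric perturbations from a Hertz potential, due to Cohen--Kegeles, Chrzanowski and Wald. We refer to \cite{KeCo79, Wa78}, and to \cite{DERS18} for its use on the De Sitter--Kerr metric.

\begin{proposition}[{\bf Cohen--Kegeles, Chrzanowski, Wald}]\sl \label{p3}
There is a linear differential operator $\CH$ of order two, from fields of spin $-2$ to complex symmetric $2$-tensors, such that $\CH \psi$ solves the linearized Einstein equations whenever $\psi$ solves the Teukolsky equation of spin $-2$. The tensor $\CH \psi$ does not depend on the above changes of tetrad, and $\CH$ has analytic coefficients in any analytic principal null tetrad. Up to a non-zero constant, its principal symbol at the covector $\zeta$ is
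\begin{equation*}
\big( \zeta (l) \, {\bf e}^{\flat} - \zeta ( {\bf e} ) \, l^{\flat} \big) \otimes \big( \zeta (l) \, {\bf e}^{\flat} - \zeta ( {\bf e} ) \, l^{\flat} \big) .
\end{equation*}
\end{proposition}

In outgoing coordinates, $l = \partial_{r}$ and $n = ( 2 X - \Delta \partial_{r} ) / 2 \rho^{2}$ are analytic across the cosmological horizon and across $\CC$. In ingoing coordinates, $\Delta l = 2 X + \Delta \partial_{r}$ and $\Delta^{-1} n = - \partial_{r} / 2 \rho^{2}$ are analytic across the event horizon. Near the pole $x = \pm 1$, the vector $e^{\pm i \varphi} {\bf e}$ is analytic, $\varphi$ being the azimuthal angle of the chart. These changes of tetrad produce exactly the factors $\Delta^{s}$ and $e^{\pm i s \varphi}$ met in Section \ref{s31}. Hence
\begin{equation*}
h_{m} = \CH \psi_{m}
\end{equation*}
is analytic on $\CM$. It solves the linearized Einstein equations for $r_{+} < r < r_{c}$, and therefore everywhere.

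Let ${\rm W}$ be the Weyl tensor of $g$, let $\dot{\rm W} [h]$ be its linearization in the direction $h$, and put
\begin{equation*}
\CW h = \dot{\rm W} [h] ( l , \overline{\bf e} , l , \overline{\bf e} ) .
\end{equation*}
This is a differential operator of order two, with smooth coefficients up to $\CC$ away from the axis. It is gauge invariant. Indeed $\dot{\rm W} [ \CL_{\xi} g ] = \CL_{\xi} {\rm W}$ and, the metric being of type D, the form ${\rm W} ( \cdot , \cdot , l , \overline{\bf e} )$ is a multiple of $l^{\flat} \wedge \overline{\bf e}^{\flat}$. This form annihilates $l$ and $\overline{\bf e}$, so all the terms of $( \CL_{\xi} {\rm W} ) ( l , \overline{\bf e} , l , \overline{\bf e} )$ vanish. Thus $\CW h$ depends only on the data of $h$ and, for $U \in \mathcal{U}$,
\begin{equation} \label{c5}
h + \CL_{\xi} g \in H^{\sigma} (U) \quad \Longrightarrow \quad \CW h \in H^{\sigma - 2} (U) .
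\end{equation}

On solutions of the linearized Einstein equations, $\dot{\rm W} [h]$ differs from the linearized Riemann tensor by terms of order zero. We have $d r (l) = 1$ and $d r ( {\bf e} ) = 0$. So, in outgoing coordinates, $\CW h$ is equal to $\pm \frac{1}{2} \partial_{r}^{2} h ( \overline{\bf e} , \overline{\bf e} )$ plus terms with at most one derivative in $r$. By Proposition \ref{p3}, the coefficient of $\partial_{r}^{2}$ in $\CH$ is a non-zero multiple of ${\bf e}^{\flat} \otimes {\bf e}^{\flat}$. Since $g ( {\bf e} , \overline{\bf e} ) = 1$, we see that $\CW h_{m}$ is a non-zero multiple of $\partial_{r}^{4} \psi_{m}$ plus terms with at most three derivatives in $r$. Now \eqref{c3}, with $s = -2$, gives
\begin{equation*}
\CW h_{m} = \widetilde{B}_{m}^{0} + (r - r_{-})^{\tau_{m} - 2} \widetilde{B}_{m} ,
\end{equation*}
with $\widetilde{B}_{m}^{0} , \widetilde{B}_{m} \in C^{\infty} ( \overline{U} )$. On $\CC$, $\widetilde{B}_{m}$ is a non-zero multiple of
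\begin{equation*}
( \tau_{m} + 2 ) ( \tau_{m} + 1 ) \tau_{m} ( \tau_{m} - 1 ) B_{m} ,
\end{equation*}
and the numerical factor does not vanish since $\tau_{m}$ is not real.

Let $\sigma > \frac{1}{2} + \beta$ be rational. By \eqref{c4} and Lemma \ref{l2}, no non-trivial finite linear combination of the $\CW h_{m}$, $m \geq m_{0}$, belongs to $H^{\sigma - 2} (U)$. The argument of Section \ref{s32}, applied to the continuous linear map which sends the data to $\CW h \in C^{\infty} (U)$, shows that the subspace
\begin{equation*}
\CE_{2} (U , \sigma ) = \{ \text{data in } \CE_{2} ; \ \CW h \in H^{\sigma - 2} (U) \}
\end{equation*}
is meager and of infinite codimension. By \eqref{c5}, the conclusion of part $(ii)$ holds for all data outside the countable union of these subspaces. Theorem \ref{mainth} is proved.

\end{document}
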